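\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}[section]

\newcommand{\ue}{\mathrm{e}}
\newcommand{\kl}{\mathrm{Kl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Swan}{\mathrm{Swan}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Fb}{\overline{\mathbf{F}}_p}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bal}{\boldsymbol\alpha}
\newcommand{\bbe}{\boldsymbol\beta}
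\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Bilinear forms with trace functions over unstructured sets]{Bilinear forms with trace functions over unstructured sets, and Sato--Tate below the square root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving in bilinear forms with trace functions modulo a prime $p$ over two sets of size $p^{\frac12-\eta}$. One set is arbitrary. The other is only required to lie in an interval of length $p^{1-\varepsilon}$, and need neither be dense there nor have small doubling. The result covers hyper-Kloosterman sums, and all symmetric powers of Kloosterman sums and of Frobenius traces of elliptic curves. It therefore gives Sato--Tate laws over such sets below the P\'olya--Vinogradov range. The proof is a Burgess amplification on the Fourier side, and rests on a rigidity property of Fourier transforms of fourfold products of sheaves.
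\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Backgrounds}
Let $p$ be a prime and $K:\bF_p\to\bC$ a bounded function. For coefficients $\bal=(\alpha_m)$ and $\bbe=(\beta_n)$ supported on non-empty sets $\cM,\cN\subseteq\bF_p^\times$, put
\[
\cB(\bal,\bbe;K)=\sum_{m\in\cM}\sum_{n\in\cN}\alpha_m\beta_nK(mn).
\]
The problem is to improve on the trivial bound $\cB(\bal,\bbe;K)\ll\|\bal\|_2\|\bbe\|_2(|\cM||\cN|)^{\frac12}$ for sets that are as small and as general as possible. When $K$ is the trace function of an $\ell$-adic sheaf, the critical size is $p^{\frac12}$. We recall what is known on either side of it.

\begin{itemize}
\item The P\'olya--Vinogradov range is $|\cM|>p^{\frac12+\varepsilon}$, $|\cN|>p^\varepsilon$. For intervals it was reached by Michel \cite{Mi95} and by Fouvry, Kowalski and Michel \cite{FKM14}. Xi \cite{Xi22} reached it for two arbitrary sets, and deduced Sato--Tate laws for Kloosterman sums and elliptic curves. For elliptic curves, the range $|\cM||\cN|>p^{1+\varepsilon}$ is due to de la Bret\`eche, Sha, Shparlinski and Voloch \cite{BSSV18}.

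\item Kowalski, Michel and Sawin \cite{KMS17,KMS20} went below this range for hyper-Kloosterman sums over two intervals, and Bag and Shparlinski \cite{BS23} replaced one interval by an arbitrary set. Fouvry, Kowalski, Michel and Sawin \cite[Theorem 1.3]{FKMS25} now treat all irreducible sheaves with non-solvable monodromy, for arbitrary $\cM$ and $\cN=[L,2L)$, down to $|\cM|L>p^{\frac34+\varepsilon}$. Their bound tolerates only a slight thinning of $\cN$: if $\cN\subseteq[L,2L)$ and both sets have $p^{\frac12}$ elements, it is non-trivial only when $L<p^{\frac12+\frac1{104}}$.

\item Following Chang \cite{Ch08}, Xi \cite{Xi22} replaced the interval by a set with $|\cN+\cN|\ll|\cN|$. He reached the size $p^{\frac37+\varepsilon}$ for hyper-Kloosterman sums.

\item The classical Kloosterman sum admits special methods. Shkredov \cite{Sh21} used growth in $\SL_2(\bF_p)$ to gain a power of $p$ when \emph{both} supports lie in intervals, which may be long. This is the closest precedent for our work, but it does not extend to the symmetric powers needed for Sato--Tate. See Blomer and Pascadi \cite{BP26} for recent bounds over shorter intervals.

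\item With no hypothesis on either set, cancellation below $p^{\frac12}$ is known for polynomial phases such as $\ue((x+x^2)/p)$, where $\ue(z)=\exp(2\pi iz)$; see Bourgain \cite{Bo05} and Lewko \cite{Le26}. For the sum of $\chi(m+n)$, Cochrane \cite{Co26} has shown that the trivial bound is not attained once both sets have $10p^{\frac25}$ elements.
\end{itemize}

As far as we know, every estimate below the P\'olya--Vinogradov range for hyper-Kloosterman sums of rank at least $3$, or for higher symmetric powers, requires one set to be nearly invariant under many additive shifts.

\subsection{Main results}
We remove this requirement. We ask only that one of the two sets should not be spread over the whole of $\bF_p$.

Our results concern \emph{admissible} sheaves (Definition \ref{def:adm}). In rank at least $2$, this means that the connected geometric monodromy group acts irreducibly and that all breaks at infinity are less than $1$. Their trace functions include the hyper-Kloosterman sums
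\[
\kl_d(a,p)=p^{\frac{1-d}2}\sum_{x_1\cdots x_d=a}\ue\Big(\frac{x_1+\cdots+x_d}p\Big)\qquad(d\geq2),
\]
all symmetric powers of $\kl_2$ and of Frobenius traces of elliptic curves, and $\chi(f(x))$ for non-trivial $\chi$ and squarefree $f$ with at least two non-zero roots.

\begin{theorem}\label{thm:main}
Let $K$ be the trace function of an admissible sheaf $\cF$, and let $r\geq2$ be an integer. Let $\cM,\cN\subseteq\bF_p^\times$ with $|\cM|\geq p^{\frac14}$, and suppose that $\cN$ is contained in an arithmetic progression in $\bF_p$ of length at most $p^{1-\frac5{4r}}$. Then
\[
\cB(\bal,\bbe;K)\ll\|\bal\|_2\|\bbe\|_2(|\cM||\cN|)^{\frac12}
\Big(\frac{p^{\frac12}}{|\cM|}\Big)^{\frac{4r-1}{64r^2}}
\Big(\frac{p^{\frac12}}{|\cN|}\Big)^{\frac14}p^{-\frac1{256r^2}}\log p,
\]
where the implied constant depends only on $r$ and the conductor $\fc(\cF)$.
\end{theorem}

\begin{corollary}\label{cor:main}
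Let $K$ be as above and $0<\varepsilon\leq\frac12$. Suppose that $\cM,\cN\subseteq\bF_p^\times$ satisfy
\begin{equation}\label{eq:range}
\begin{gathered}
|\cM|\geq p^{\frac12-\frac{\varepsilon}{120}},\qquad |\cN|\geq p^{\frac12-\frac{\varepsilon^2}{800}},\\
\cN\text{ lies in an arithmetic progression of length at most }p^{1-\varepsilon}.
\end{gathered}
\end{equation}
Then, with an implied constant depending only on $\varepsilon$ and $\fc(\cF)$,
\[
\cB(\bal,\bbe;K)\ll\|\bal\|_2\|\bbe\|_2(|\cM||\cN|)^{\frac12}p^{-\frac{\varepsilon^2}{1600}}.
\]
\end{corollary}

Thus $\cN$ may be \emph{any} set of positive integers up to $p^{1-\varepsilon}$ of the stated size. A typical such set with about $p^{\frac12}$ elements has a sumset of size about $|\cN|^{2-2\varepsilon}$. In the other direction, a set of bounded doubling and size at most $p^{\frac23}$ always lies in a progression of length $p^{1-\varepsilon}$, for some fixed $\varepsilon>0$ and large $p$, by Green and Ruzsa \cite{GR06}. So our structural hypothesis is much weaker than those above. The exponents, which we have not optimized, are weaker as well.

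Theorem \ref{thm:main} follows from a moment estimate.

\begin{theorem}\label{thm:moment}
Let $K,r,\cM$ be as in Theorem $\ref{thm:main}$, and let $\cP\subseteq\bF_p$ be an arithmetic progression of length at most $p^{1-\frac5{4r}}$. Then
\[
\sum_{n\in\cP}\Big|\sum_{m\in\cM}\alpha_mK(mn)\Big|^4\ll\|\bal\|_2^4|\cM|^2p^{\frac12}\varTheta\log p,
\qquad
\varTheta=\Big(\frac{p^{\frac12}}{|\cM|}\Big)^{\frac{4r-1}{16r^2}}p^{-\frac1{64r^2}}.
\]
\end{theorem}

Extending the sum to $\bF_p$, as in \cite{Xi22}, gives this with $1$ in place of $\varTheta\log p$. The factor $p^{\frac12}$ then comes from Deligne's theorem, and is the source of the P\'olya--Vinogradov barrier.

\begin{remark}
We do not settle the case of two completely arbitrary sets. That case contains the open problem of bounding sums of $K$ over multiplicative subgroups of order below $p^{\frac12}$. Its analogue over $\bF_{p^2}$ is false: for $a\in\bF_p^\times$ the normalized Kloosterman sum over $\bF_{p^2}$ equals $2-\kl_2(a,p)^2$, whose mean value tends to $1$. Some hypothesis on the sheaf is also necessary, since Corollary \ref{cor:main} fails for $K(x)=\ue(x/p)$ and for $K(x)=\chi(x)$.
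\end{remark}

\subsection{Sato--Tate distribution of Kloosterman sums and elliptic curves}
Let $\mu_{\mathrm{ST}}$ be the measure $\frac1{2\pi}\sqrt{4-x^2}\,\mathrm{d}x$ on $[-2,2]$. Katz \cite{Ka88} proved that the numbers $\kl_2(a,p)$, $a\in\bF_p^\times$, equidistribute with respect to $\mu_{\mathrm{ST}}$. Since Corollary \ref{cor:main} applies to every symmetric power, this law persists over products of two unstructured sets, both smaller than $p^{\frac12}$.

\begin{theorem}\label{thm:Kl}
Fix $0<\varepsilon\leq\frac12$. For each large prime $p$, choose $a\in\bF_p^\times$ and $\cM,\cN\subseteq\bF_p^\times$ satisfying \eqref{eq:range}. Then the multiset
\[
\{\kl_2(amn,p):m\in\cM,\ n\in\cN\}
\]
equidistributes with respect to $\mu_{\mathrm{ST}}$ as $p\to\infty$.
\end{theorem}

Next fix a family $E(t):y^2=x^3+A(t)x+B(t)$ with $A,B\in\bZ[t]$, non-zero discriminant $\varDelta(t)$ and non-constant $j$-invariant. For $t\in\bF_p$ with $\varDelta(t)\neq0$, put $a_p(t)=p+1-|E(t)(\bF_p)|$.

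\begin{theorem}\label{thm:ell}
With $\varepsilon,a,\cM,\cN$ as in Theorem $\ref{thm:Kl}$, the multiset
\[
\{a_p(amn)/\sqrt p:m\in\cM,\ n\in\cN,\ \varDelta(amn)\neq0\}
\]
equidistributes with respect to $\mu_{\mathrm{ST}}$ as $p\to\infty$.
\end{theorem}

Here is the idea of the proof. We majorize the progression by a Fej\'er kernel and expand the fourth power. This leads to short sums over $h$ of
\[
C(\xi,h)=p^{-\frac12}\sum_nK(x_1n)K(x_2n)\overline{K(x_3n)K(x_4n)}\,\ue(hn/p),\qquad\xi=(x_1,\dots,x_4)\in\cM^4.
\]
We show that, outside a hypersurface, such a short sum is large for at most about $p^2$ points $\xi\in\bF_p^4$. This alone is not enough, because $|\cM|^4$ is also about $p^2$. However, the same progression is majorized by the dilate of the kernel by any small integer $u$, and $C(\xi,uh)=C(\xi/u,h)$. No set $\cM$ of our size is nearly invariant under all these dilations. Hence the points $\xi/u$ outnumber the exceptional ones. This amplification is modelled on that of Burgess \cite{Bu62}, but it acts on the frequencies $h$ and never shifts $\cM$ or $\cN$.

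To count the exceptional points we use the moment method of Xu \cite{Xu20}, in the general form of \cite{FKMS25}. It requires an independence statement for the sheaves attached to $h\mapsto C(\xi,h)$. We prove this without computing their monodromy groups. We show that the monodromy Lie algebra, as a Galois representation, determines a generic $\xi$ up to boundedly many choices, and that this is enough.

Section \ref{sec:sheaves} collects the tools on sheaves. Section \ref{sec:fourier} studies $C(\xi,h)$. Theorems \ref{thm:main} and \ref{thm:moment} are proved in Section \ref{sec:amplify}, and Theorems \ref{thm:Kl} and \ref{thm:ell} in Section \ref{sec:ST}.

\section{Trace functions and sheaves}\label{sec:sheaves}

\subsection{Trace functions}
Fix a prime $\ell\neq p$ and identify $\overline{\mathbf Q}_\ell$ with $\bC$. The letter $k$ denotes a finite field of characteristic $p$, and $\psi_k(x)=\ue(\mathrm{Tr}_{k/\bF_p}(x)/p)$. By a \emph{sheaf on the line} we mean a middle-extension $\ell$-adic sheaf $\cF$ on $\bA^1$ over a finite field, pure of weight $0$ where it is lisse. We write $t_\cF(x;k)$ for its trace function over an extension $k$ of the base field. Its conductor is
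\[
\fc(\cF)=\rank(\cF)+\sum_x(1+\Swan_x(\cF)),
\]
where $x$ runs over the singularities in $\mathbf P^1(\Fb)$. Tensor products and duals are taken on the lisse locus and then middle-extended.

Such a sheaf gives a representation of the absolute Galois group $\Gamma$ of $\Fb(T)$. The words ``irreducible'' and ``trivial'', and the sign $\simeq$, refer to this representation. The Zariski closure of its image is the geometric monodromy group. The sheaf is \emph{Lie-irreducible} if the Lie algebra of this group acts irreducibly.

By Deligne \cite[1.3.9, 3.4.1]{De80}, both the representation and the Lie algebra are semisimple. His Riemann Hypothesis gives
\begin{align}
\sum_{x\in k}t_\cF(x;k)&\ll|k|^{\frac12}&&\text{if $\cF$ has no non-zero $\Gamma$-invariants,}\label{eq:RH}\\
\Big|\sum_{x\in k}t_\cF(x;k)\overline{t_\cG(x;k)}\Big|&=|k|+O(|k|^{\frac12})&&\text{if $\cF\simeq\cG$ is irreducible,}\label{eq:RH2}
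\end{align}
with constants depending only on the conductors.

We need two standard facts. The first is part of the theory of the Fourier transform of Deligne and Laumon. See \cite[Chapter 8]{Ka88} and \cite[\S\S7.3--7.5]{Ka90}, and \cite[Proposition 8.2]{FKM15} for the conductor.

\begin{lemma}\label{lm:FT}
Let $\cG$ be an irreducible non-trivial sheaf on the line whose breaks at $\infty$ are all less than $1$. There is an irreducible sheaf on the line $\widehat\cG$, with conductor bounded in terms of $\fc(\cG)$, such that
\[
t_{\widehat\cG}(h;k)=-|k|^{-\frac12}\sum_{n\in k}t_\cG(n;k)\psi_k(hn)\qquad(h\in k).
\]
It is lisse on $\Gm$ and its breaks at $\infty$ are at most $1$. If two such sheaves satisfy $\widehat\cG_2\simeq\widehat\cG_1\otimes\cL_{\psi(\theta h)}$ with $\theta\in\Fb$, then $\cG_2$ is isomorphic to an additive translate of $\cG_1$.
\end{lemma}

\begin{lemma}[Katz {\cite[7.2.6]{Ka90}}]\label{lm:Katz}
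Let $\cC$ be irreducible and lisse on $\Gm$, with $p>2\,\rank(\cC)+1$. Then $\cC$ is either Lie-irreducible or Kummer induced. In the second case $\cC\otimes\cL_\chi\simeq\cC$ for the multiplicative characters $\chi$ of some order $d$ with $2\leq d\leq\rank(\cC)$.
\end{lemma}

\subsection{Admissible sheaves}

\begin{definition}\label{def:adm}
A sheaf on the line over $\bF_p$ is admissible if
\begin{itemize}
\item it is Lie-irreducible;
\item all its breaks at $\infty$ are less than $1$;
\item either its rank is at least $2$, or it has rank $1$ and at least two singularities in $\Gm(\Fb)$.
\end{itemize}
\end{definition}

For $p>2$ and $d\geq2$, the Kloosterman sheaf with trace function $(-1)^{d-1}\kl_d(\cdot,p)$ on $\bF_p^\times$ has geometric monodromy group $\SL_d$ or $\mathrm{Sp}_d$, and its breaks at $\infty$ equal $1/d$ \cite[Theorems 4.1.1 and 11.1]{Ka88}. So it is admissible. When $d=2$, so are all its non-trivial symmetric powers.

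For large $p$, the sheaf with trace function $a_p(t)/\sqrt p$ is tame and has geometric monodromy group $\SL_2$ \cite[3.5.5]{De80}. Its non-trivial symmetric powers are therefore admissible too. In all these examples the conductor is bounded independently of $p$.

\subsection{Adjoint factors and correlations}
Let $\fg$ be the Lie algebra of the geometric monodromy group of a sheaf on the line $\cF$. The group $\Gamma$ acts on $\fg$, which is a subrepresentation of $\cF\otimes\cF^\vee$.

\begin{definition}
An adjoint factor of $\cF$ is the isomorphism class of an irreducible constituent of this representation of $\Gamma$ on $\fg$. The set of adjoint factors is denoted by $\Lambda(\cF)$.
\end{definition}

A $\Gamma$-stable subspace of $\fg$ is an ideal, so each adjoint factor has dimension at least $3$. We have $\Lambda(\cF^\vee)=\Lambda(\cF)$ and $|\Lambda(\cF)|\leq\rank(\cF)^2$. If $\cF$ is Lie-irreducible of rank at least $2$, then $\Lambda(\cF)$ is non-empty. The next lemma is a variant of the Goursat--Kolchin--Ribet criterion; compare \cite[\S1.8]{Ka90} and \cite[\S3]{FKMS25}.

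\begin{lemma}\label{lm:Goursat}
Let $\cF_1,\dots,\cF_s$ be Lie-irreducible sheaves on the line, of rank at most $R$.

$(1)$ If some adjoint factor belongs to $\Lambda(\cF_i)$ for exactly one index $i$, then $\cF_1\otimes\cdots\otimes\cF_s$ has no non-zero $\Gamma$-invariants.

$(2)$ If the sets $\Lambda(\cF_i)$ are pairwise disjoint, then $\cF_1\otimes\cdots\otimes\cF_s$ is Lie-irreducible, and its set of adjoint factors is their union.

$(3)$ If the sets $\Lambda(\cF_i)$ are all equal, then the $\cF_i$ fall into $O_R(1)$ classes up to twisting by characters of $\Gamma$, independently of $s$.
\end{lemma}

\begin{proof}
Let $V_i$ be the representation and $\fg_i$ the Lie algebra attached to $\cF_i$. Let $\fh$ be the semisimple Lie algebra attached to $\bigoplus\cF_i$. It is the direct sum of its minimal $\Gamma$-stable ideals $\fa$, which are irreducible representations of $\Gamma$. They are pairwise non-isomorphic, because a $\Gamma$-isomorphism commutes with $\fh$, while $\fa$ acts non-trivially on itself and trivially on the others. The map $\fh\to\fg_i$ is surjective and $\Gamma$-equivariant. Hence $\fa$ acts non-trivially on $V_i$ if and only if its class lies in $\Lambda(\cF_i)$.

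In case (1), some $\fa$ acts non-trivially on $V_i$ and trivially on the other factors. The space $V_i^{\fa}$ is proper and $\Gamma$-stable, hence zero. So $\fa$ kills no non-zero vector of the tensor product.

In case (2) we have $\fh=\bigoplus\fg_i$, which acts irreducibly and faithfully on $\bigotimes V_i$.

In case (3) every map $\fh\to\fg_i$ is an isomorphism, so $\dim\fh\leq R^2$. Thus $\fh$ has $O_R(1)$ irreducible modules of dimension at most $R$. If $V_i$ and $V_j$ are isomorphic as $\fh$-modules, then $\Gamma$ acts on the line $\Hom_\fh(V_i,V_j)$, and $V_j\simeq V_i\otimes\Hom_\fh(V_i,V_j)$.
\end{proof}

A sheaf may share its adjoint factors with several different sheaves. The following count shows that this does no harm. Its proof uses a special case of Finner's inequality \cite{Fi92}.

\begin{lemma}\label{lm:count}
Let $Y$ be a finite set. Attach to each $y\in Y$ a set $\Lambda_y$ of size at most $R$, in such a way that no set is attached to more than $B$ elements. Consider the tuples $(y_1,\dots,y_{2s})\in Y^{2s}$ such that, for each $i$, every element of $\Lambda_{y_i}$ lies in $\Lambda_{y_j}$ for some $j\neq i$. Their number is $O_{R,B,s}(|Y|^s)$.
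\end{lemma}

\begin{proof}
Given such a tuple, list the elements of $\bigcup_i\Lambda_{y_i}$ as $\lambda_1,\dots,\lambda_e$, and put $J_i=\{j:\lambda_j\in\Lambda_{y_i}\}$. There are $O_{R,s}(1)$ possibilities for $(e,J_1,\dots,J_{2s})$, and we fix one. Each $j\leq e$ lies in at least two of the $J_i$.

Let $f_i((\lambda_j)_{j\in J_i})$ be $1$ if its arguments are distinct and form one of the sets $\Lambda_y$, and $0$ otherwise. Then $\|f_i\|_2^2\leq R!\,|Y|$. For $b\geq2$ and non-negative functions $g_1,\dots,g_b$, Cauchy's inequality gives $\sum_\lambda g_1(\lambda)\cdots g_b(\lambda)\leq\|g_1\|_2\cdots\|g_b\|_2$. We apply this to $\lambda_1,\dots,\lambda_e$ in turn. The number of tuples with the given pattern is then at most
\[
B^{2s}\sum_{\lambda_1,\dots,\lambda_e}\prod_if_i\leq B^{2s}\prod_i\|f_i\|_2\leq B^{2s}(R!\,|Y|)^s.\qedhere
\]
\end{proof}

\begin{lemma}\label{lm:affine}
Let $\cF$ be admissible and $V,V'\in\Lambda(\cF)$. The number of invertible affine maps $\gamma$ over $\Fb$ with $\gamma^*V'\simeq V$ is bounded in terms of $\fc(\cF)$.
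\end{lemma}

\begin{proof}
It suffices to bound the stabilizer of $V$. As a constituent of $\cF\otimes\cF^\vee$, the representation $V$ has bounded conductor, and its breaks at $\infty$ are less than $1$. Let $S$ be its set of singularities in $\bA^1$. If $S$ were empty, the Euler characteristic $\dim V-\Swan_\infty(V)$ on $\bA^1$ would be positive. This is impossible, since $H_c^0$ and $H_c^2$ vanish.

The stabilizer preserves $S$, so it has at most $|S|^2$ elements if $|S|\geq2$. Otherwise we may translate so that $S=\{0\}$, and the stabilizer is a subgroup of $\Fb^\times$. Suppose it contains a subgroup of order $d$. An irreducible representation that is invariant under a finite cyclic Galois group descends. So $V$ is a pull-back under $x\mapsto x^d$, and $d$ divides $\Swan_0(V)+\Swan_\infty(V)$. This integer is positive, because the tame fundamental group of $\Gm$ is abelian and $\dim V>1$. Hence $d$ is bounded. Since $\Fb^\times$ is a torsion group, the lemma follows.
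\end{proof}

For admissible $\cF$ we define a set $\varOmega\subseteq\Fb^\times$ of \emph{exceptional ratios}. In rank at least $2$, it consists of those $t$ for which $\cF$ and $[\times t]^*\cF$ have a common adjoint factor. In rank $1$, it consists of those $t$ for which they have a common singularity in $\Gm$. The set $\varOmega$ contains $1$, and is stable under inversion and under $\mathrm{Gal}(\Fb/\bF_p)$. Its size is bounded in terms of $\fc(\cF)$; this is Lemma \ref{lm:affine} in rank at least $2$, and is clear in rank $1$.

\subsection{Stratification}
Let $k_0$ be a finite field. We consider functions $t(v;k)$, defined for finite extensions $k/k_0$ and $v\in k^n$. We call $t$ a \emph{bounded family} if it is the trace function of a constructible complex on $\bA^n_{k_0}$ which is mixed of integral weights and has complexity $O(1)$ in the sense of \cite{SFFK23}. We use two consequences of that theory.

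First, start from sheaves on the line of bounded conductor. Take products, substitutions by polynomials of bounded degree, sums over some of the variables, half Tate twists, and extensions by zero from complements of hypersurfaces of bounded degree. Boundedly many such steps produce a bounded family \cite[Theorem 6.8 and \S7]{SFFK23}; for the weights see \cite[\S3.3]{De80}.

Second, for a complex of complexity $O(1)$, one can partition $\bA^n_{k_0}$ into $O(1)$ smooth irreducible locally closed subvarieties of degree $O(1)$, on each of which the cohomology sheaves are lisse of total rank $O(1)$. This follows by iterating \cite[Theorem 6.23]{SFFK23}.

The next lemma is Xu's principle \cite{Xu20} in the generality of \cite[\S2]{FKMS25}. We include the short proof. The degree of a variety means the sum of the degrees of its components.

\begin{lemma}\label{lm:Xu}
Let $t$ be a bounded family on $\bA^n_{k_0}$, and let $s\geq1$ and $w$ be integers. Suppose that
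\[
\sum_{v\in k^n}|t(v;k)|^{2s}\ll|k|^{n+sw}
\]
for all finite extensions $k/k_0$. Then for each $j\geq1$ there is a closed subvariety $W_j\subseteq\bA^n_{k_0}$, of dimension at most $n-js$ and degree $O(1)$, such that
\[
t(v;k)\ll|k|^{\frac{w+j-1}2}\qquad\text{for all $k$ and all $v\in k^n\setminus W_j(k)$}.
\]
\end{lemma}

\begin{proof}
Let $Z$ be a stratum of the partition above. In the Grothendieck group of lisse sheaves on $Z$, write the class of the complex as $\sum n_i[V_i]$. Here $n_i\neq0$ and the $V_i$ are distinct, arithmetically irreducible and pure. We may ignore $Z$ if this sum is empty. Let $w_Z$ be the largest weight that occurs. Then $t(v;k)\ll|k|^{w_Z/2}$ on $Z(k)$.

View $Z$ as a geometrically connected variety over its field of constants, and let $k$ run over the extensions of that field, ordered by degree. By Deligne's theorem and Schur's lemma, the sequence
\[
|k|^{-\dim Z-w_Z}\sum_{v\in Z(k)}|t(v;k)|^2
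\]
has mean value $\sum n_i^2\geq1$, the sum being over the $V_i$ of weight $w_Z$. By H\"older's inequality, the $2s$-th moment of $t$ is $\gg|k|^{\dim Z+sw_Z}$ for infinitely many $k$. Thus $\dim Z\leq n-s(w_Z-w)$. Take for $W_j$ the closure of the union of the strata with $w_Z\geq w+j$.
\end{proof}

We shall also use the Schwartz--Zippel lemma in two forms, both proved by induction on the number of variables. A subvariety of $\bA^n$ of dimension $d$ and degree $O(1)$ meets a grid $\cH^n$ in $O(|\cH|^d)$ points. For a non-zero polynomial $P$ in four variables,
\begin{equation}\label{eq:SZ}
\sum_{P(m_1,\dots,m_4)=0}|\alpha_{m_1}\cdots\alpha_{m_4}|\leq(\deg P)\|\bal\|_\infty\|\bal\|_1^3.
\end{equation}

\section{Fourier transforms of fourfold products}\label{sec:fourier}

In this section $\cF$ is admissible. Implied constants may depend on $\fc(\cF)$, and $p$ is large in terms of $\fc(\cF)$. Let $K(x;k)=t_\cF(x;k)$ if $x\neq0$ and $\cF$ is lisse at $x$, and let $K(x;k)=0$ otherwise. For $\xi=(x_1,\dots,x_4)\in(k^\times)^4$ and $n,h\in k$, put
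\begin{align*}
G(\xi,n;k)&=K(x_1n;k)K(x_2n;k)\overline{K(x_3n;k)K(x_4n;k)},\\
C(\xi,h;k)&=|k|^{-\frac12}\sum_{n\in k}G(\xi,n;k)\psi_k(hn).
\end{align*}
We omit $k$ when it is clear from the context. Extended by zero, $C$ and $\overline C$ are bounded families. A change of variable gives
\begin{equation}\label{eq:homog}
C(\xi,uh)=C(\xi/u,h)\qquad(u\in k^\times).
\end{equation}
Our goal is the following estimate.

\begin{proposition}\label{prop:key}
There is a non-zero polynomial $P\in\bF_p[x_1,\dots,x_4]$ of degree $O(1)$, divisible by $x_1x_2x_3x_4$, with the following property. Let $X=\{P\neq0\}$, and let $l$ be a positive multiple of $4$. For every $\cH\subseteq\bF_p^\times$ and all complex numbers $\gamma_h$ with $|\gamma_h|\leq1$,
\[
\sum_{\xi\in X(\bF_p)}\Big|\sum_{h\in\cH}\gamma_hC(\xi,h)\Big|^{2l}\ll_l|\cH|^lp^4+|\cH|^{2l}p^2.
\]
\end{proposition}

\subsection{Individual bounds}
Call $\xi$ \emph{paired} if for every $i$ there is some $j\neq i$ with $x_i/x_j\in\varOmega$. A paired point satisfies $x_a=tx_b$ and $x_c=t'x_d$, where $\{a,b,c,d\}=\{1,2,3,4\}$ and $t,t'\in\varOmega\cdot\varOmega$. So there are $O(|k|^2)$ paired points in $(k^\times)^4$. By Cauchy's inequality we also have
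\begin{equation}\label{eq:paired}
\sum_{(m_1,\dots,m_4)\text{ paired}}|\alpha_{m_1}\cdots\alpha_{m_4}|\ll\|\bal\|_2^4.
\end{equation}
Consider the sheaf on the line
\[
\cG_\xi=[\times x_1]^*\cF\otimes[\times x_2]^*\cF\otimes[\times x_3]^*\cF^\vee\otimes[\times x_4]^*\cF^\vee.
\]
It has conductor $O(1)$, and its breaks at $\infty$ are less than $1$. Its trace function is $O(1)$, and equals $G(\xi,n)$ for all but $O(1)$ values of $n$.

\begin{lemma}\label{lm:individual}
We have $C(\xi,h;k)\ll1$ unless $h=0$ and $\xi$ is paired.
\end{lemma}

\begin{proof}
By \eqref{eq:RH}, it suffices to show that $\cG_\xi\otimes\cL_{\psi(hn)}$ has no invariants. If $h\neq0$, all its breaks at $\infty$ equal $1$. Suppose that $h=0$ and $\xi$ is not paired. If $\rank(\cF)\geq2$, we apply Lemma \ref{lm:Goursat}(1). If $\rank(\cF)=1$, one of the four factors is ramified at a point where the other three are lisse, so $\cG_\xi$ is non-trivial.
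\end{proof}

\subsection{Generic properties}
Let $X_1\subseteq\Gm^4$ be the open set on which $x_i/x_j\notin\varOmega$ for all $i\neq j$. Let $\xi\in X_1(\Fb)$. If $\rank(\cF)\geq2$, Lemma \ref{lm:Goursat}(2) shows that $\cG_\xi$ is irreducible and that
\begin{equation}\label{eq:union}
\Lambda(\cG_\xi)=\bigcup_{1\leq i\leq4}[\times x_i]^*\Lambda(\cF).
\end{equation}
If $\rank(\cF)=1$, then $\cG_\xi$ is ramified at $z/x_i$ for every $i$ and every singularity $z\in\Gm$ of $\cF$.

In both cases Lemma \ref{lm:FT} applies, and we put $\cC_\xi=\widehat\cG_\xi$. Its rank is at most some $R=O(1)$. Whenever $k$ contains the coordinates of $\xi$,
\begin{equation}\label{eq:Ctrace}
C(\xi,h;k)=-t_{\cC_\xi}(h;k)+O(|k|^{-\frac12})\qquad(h\in k).
\end{equation}

\begin{lemma}\label{lm:generic}
There is a non-zero $P\in\bF_p[x_1,\dots,x_4]$ of degree $O(1)$ such that $X=\{P\neq0\}$ is contained in $X_1$ and, for every $\xi\in X(\Fb)$,

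$(1)$ the inertia group $I_0$ at $0$ fixes a non-zero vector of $\cC_\xi$;

$(2)$ $\cC_\xi$ is Lie-irreducible.
\end{lemma}

\begin{proof}
We show that each property holds outside a proper closed subvariety of degree $O(1)$ defined over $\bF_p$. This suffices, since such a subvariety lies in a hypersurface of degree $O(1)$ over $\bF_p$.

(1) Let $\pi$ be the projection $(\xi,n)\mapsto\xi$. Let $\cR$ be $R^1\pi_!$ of the tensor product sheaf, extended by zero, whose trace function is $G(\xi,n)$. It has complexity $O(1)$ and integral weights at most $1$. Over $X_1$ the other direct images vanish, so the trace function of $\cR$ there is $-S(\xi;k)$, where
\[
S(\xi;k)=\sum_{n\in k}G(\xi,n;k)=|k|^{\frac12}C(\xi,0;k).
\]
The sheaf $\cR$ is lisse on a dense open set $X_2\subseteq X_1$ whose complement has degree $O(1)$. Its weights are the same at all points of $X_2$ \cite[3.4.1]{De80}.

Suppose that the weight $1$ does not occur. Then $S\ll1$ on $X_2$. Using Lemma \ref{lm:individual} at the unpaired points outside $X_2$, and the trivial bound at the paired points, we get
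\[
\sum_{\xi\in(k^\times)^4}|S(\xi;k)|^2\ll|k|^4+|k|^3\cdot|k|+|k|^2\cdot|k|^2\ll|k|^4.
\]
But the left side equals
\[
\sum_{n,n'\in k^\times}\Big|\sum_{x\in k^\times}K(xn)\overline{K(xn')}\Big|^4.
\]
By \eqref{eq:RH2}, the terms with $n=n'$ contribute $\gg|k|^5$ for large $k$. This is a contradiction.

So the weight $1$ occurs at every $\xi\in X_2(\Fb)$, and $S(\xi;k)$ is unbounded as $k$ varies. By \eqref{eq:Ctrace}, we have $t_{\cC_\xi}(0;k)\neq0$ for some $k$. Thus the stalk of the middle extension $\cC_\xi$ at $0$ is non-zero, which is (1).

(2) Let $2\leq d\leq R$, and let $k_0$ be generated over $\bF_p$ by the $d$-th roots of unity. Let $\chi$ be a character of $k_0^\times$ of order $d$, extended to larger fields by the norm. Consider the bounded family
\[
T(\xi;k)=\sum_{h\in k^\times}\chi(h)|C(\xi,h;k)|^2.
\]
Opening the square and evaluating the Gauss sum, we find
\[
|T(\xi;k)|^2=\frac1{|k|}\Big|\sum_{n\neq n'}\overline\chi(n-n')G(\xi,n)\overline{G(\xi,n')}\Big|^2.
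\]
Expand the right side and sum over $\xi$. The four coordinates of $\xi$ separate, and each gives a sum of the form $S$ or $\overline S$. By Lemma \ref{lm:individual},
\[
\sum_{\xi\in(k^\times)^4}|T(\xi;k)|^2\leq\frac1{|k|}\sum_{\mathbf n\in(k^\times)^4}|S(\mathbf n;k)|^4\ll\frac{|k|^4|k|^2+|k|^2|k|^4}{|k|}\ll|k|^5.
\]
Lemma \ref{lm:Xu}, with $n=4$ and $s=w=j=1$, shows that $T(\xi;k)\ll|k|^{\frac12}$ outside a proper closed subvariety of degree $O(1)$. Remove this subvariety and its conjugates over $\bF_p$, for every $d$.

Let $\xi\in X_1(\Fb)$ be a remaining point. If $\cC_\xi\otimes\cL_\chi\simeq\cC_\xi$, then \eqref{eq:RH2} and \eqref{eq:Ctrace} give $|T(\xi;k)|=|k|+O(|k|^{\frac12})$. This is impossible for large $k$. Lemma \ref{lm:Katz} now gives (2).
\end{proof}

\subsection{Rigidity}
We fix $P$ and $X$ as in Lemma \ref{lm:generic}.

\begin{lemma}\label{lm:rigid}
For any $k$ and any set $\Lambda$, there are $O(1)$ points $\xi\in X(k)$ with $\Lambda(\cC_\xi)=\Lambda$.
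\end{lemma}

\begin{proof}
By Lemmas \ref{lm:generic}(2) and \ref{lm:Goursat}(3), it suffices to fix $\xi_0\in X(k)$ and count the $\xi\in X(k)$ with
\[
\cC_\xi\simeq\cC_{\xi_0}\otimes\cL_\xi
\]
for some character $\cL_\xi$ of $\Gamma$. This character occurs in $\Hom(\cC_{\xi_0},\cC_\xi)$. By Lemma \ref{lm:FT}, it is unramified on $\Gm$ and has Swan conductor at most $1$ at $\infty$.

By Lemma \ref{lm:generic}(1), the restriction of $\cL_\xi^{-1}$ to $I_0$ is a subrepresentation of $\cC_{\xi_0}|_{I_0}$. It therefore takes at most $R$ values, and we may restrict to the $\xi$ giving one of them. Fix one such point $\xi$, and let $\xi'=(x_1',\dots,x_4')$ be any other. Then $\cL_{\xi'}\otimes\cL_\xi^{-1}$ is unramified on $\bA^1$, with Swan conductor at most $1$ at $\infty$. Hence it is $\cL_{\psi(\theta h)}$ for some $\theta\in\Fb$ (see \cite[\S8.5]{Ka88}). Lemma \ref{lm:FT} gives
\begin{equation}\label{eq:translate}
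\cG_{\xi'}\simeq[n\mapsto n+b]^*\cG_\xi
\end{equation}
for some $b\in\Fb$. We claim that this leaves $O(1)$ choices for each $x_i'$.

Suppose that $\rank(\cF)\geq2$, and choose $V\in\Lambda(\cF)$. By \eqref{eq:union} and \eqref{eq:translate}, there are $j$ and $V'\in\Lambda(\cF)$ with
\[
[\times x_i']^*V\simeq[n\mapsto x_j(n+b)]^*V'.
\]
So $V$ is the pull-back of $V'$ by an affine map of slope $x_j/x_i'$. By Lemma \ref{lm:affine}, there are $O(1)$ possible slopes.

Suppose that $\rank(\cF)=1$, and let $z\neq z'$ be singularities of $\cF$ in $\Gm$. Then $\cG_{\xi'}$ is ramified at $z/x_i'$ and $z'/x_i'$. By \eqref{eq:translate}, the number $(z-z')/x_i'$ is a difference of two singularities of $\cG_\xi$. There are $O(1)$ such differences.
\end{proof}

\begin{remark}
Rigidity can fail for twofold products, which is why we use the fourth moment. For $K=\kl_2$, the Fourier transform of $K(x_1n)K(x_2n)$ is essentially $\ue(-(x_1+x_2)\bar h/p)\kl_2(x_1x_2\bar h^2,p)$, where $h\bar h=1$. Its adjoint factor depends only on $x_1x_2$.
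\end{remark}

\subsection{Proof of Proposition \ref{prop:key}}
Write $l=4s$; constants may now depend on $s$. For $\bh\in(k^\times)^{2l}$ put
\[
\varSigma(\bh;k)=\sum_{\xi\in X(k)}\prod_{1\leq j\leq l}C(\xi,h_j)\overline{C(\xi,h_{j+l})}.
\]
Extended by zero, this is a bounded family on $\bA^{2l}_{\bF_p}$. Changing the order of summation gives
\[
\sum_{\bh}|\varSigma(\bh;k)|^{2s}=\sum_{\xi_1,\dots,\xi_{2s}\in X(k)}\Big|\sum_{h\in k^\times}\prod_{1\leq i\leq s}C(\xi_i,h)\overline{C(\xi_{i+s},h)}\Big|^{2l}.
\]
The sum over $h$ is always $O(|k|)$. If some adjoint factor lies in $\Lambda(\cC_{\xi_i})$ for exactly one $i$, it is $O(|k|^{\frac12})$, by \eqref{eq:Ctrace}, Lemma \ref{lm:Goursat}(1) and \eqref{eq:RH}. By Lemmas \ref{lm:rigid} and \ref{lm:count}, the number of other tuples is $O(|X(k)|^s)=O(|k|^{4s})$. Hence
\[
\sum_\bh|\varSigma(\bh;k)|^{2s}\ll|k|^{8s+l}+|k|^{4s+2l}\ll|k|^{2l+4s}.
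\]

Apply Lemma \ref{lm:Xu} with $n=2l$ and $w=4$. For $1\leq j\leq4$, we obtain $\varSigma(\bh;\bF_p)\ll p^{\frac{3+j}2}$ outside a variety $W_j$ that meets $\cH^{2l}$ in $O(|\cH|^{2l-js})$ points. On $W_4$ we use the trivial bound $O(p^4)$. The sum in the proposition is therefore at most
\[
\sum_{\bh\in\cH^{2l}}|\varSigma(\bh;\bF_p)|\ll\sum_{0\leq j\leq4}|\cH|^{2l-js}p^{2+\frac j2}\ll|\cH|^{2l}p^2+|\cH|^lp^4.
\]
This proves Proposition \ref{prop:key}.\qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:moment}: Amplification}\label{sec:amplify}

\subsection{Dilations by small primes}
The following lemma says that a small set cannot be nearly invariant under many small primes. It uses the familiar fact that congruences between small products are equalities, as in the study of small integers in cosets of subgroups \cite{BKS08}.

\begin{lemma}\label{lm:dilate}
Let $r\geq2$, let $\cU$ be a set of primes less than $p^{\frac1r}$, and let $\bal$ be supported on $\cM\subseteq\bF_p^\times$. Then
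\[
\sum_{u,u'\in\cU}\sum_{x\in\bF_p^\times}|\alpha_{ux}\alpha_{u'x}|\leq r\,|\cU||\cM|^{\frac1r}\|\bal\|_2^2.
\]
\end{lemma}

\begin{proof}
For a character $\chi$ of $\bF_p^\times$, put $A(\chi)=\sum_m|\alpha_m|\chi(m)$ and $U(\chi)=\sum_{u\in\cU}\chi(u)$. Let $\mathbf E$ denote the average over $\chi$. The left side equals $\mathbf E|AU|^2$. By H\"older's inequality,
\[
\mathbf E|AU|^2\leq(\mathbf E|A|^2)^{1-\frac1r}\big(\max|A|^2\cdot\mathbf E|U|^{2r}\big)^{\frac1r}.
\]
Here $\mathbf E|A|^2=\|\bal\|_2^2$ and $\max|A|^2\leq|\cM|\|\bal\|_2^2$. A product of $r$ elements of $\cU$ is less than $p$, so unique factorization gives $\mathbf E|U|^{2r}\leq r!\,|\cU|^r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:moment}}
We may assume that $p$ is large in terms of $r$ and $\fc(\cF)$, and that $\|\bal\|_2=1$. Write $M=|\cM|$, so that $\|\bal\|_1\leq M^{\frac12}$, and put $f(n)=\sum_m\alpha_mK(mn)$. Note that
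\begin{equation}\label{eq:Theta}
\varTheta^{16r}=p^{2-\frac3{4r}}M^{-4+\frac1r},\qquad\text{so that}\qquad\varTheta\geq\max\{p^{-\frac1{8r}},M^{-\frac1{4r}}\}.
\end{equation}

As in Section \ref{sec:fourier}, we set $K$ equal to zero at $0$ and at the singularities of $\cF$. For $n\neq0$ this changes $f(n)$ by $O(\sum_z|\alpha_{z/n}|)$, where $z$ runs over the singularities in $\bF_p^\times$. It changes $f(0)$ by $O(M^{\frac12})$. The fourth powers of these changes sum to $O(M^2)$, which is acceptable by \eqref{eq:Theta}.

After dilating $\cM$, we may assume that $\cP$ has common difference $1$. After cutting $\cP$ into at most eight pieces, we may assume that
\[
\cP\subseteq\{n_0+v:0\leq v\leq\tfrac18p^{1-\frac5{4r}}\}.
\]

\smallskip
\emph{A family of majorants.} Let $H=\lceil p^{\frac1{4r}}\rceil$, and divide $\mathbf R/\bZ$ into $4H$ equal arcs. By the pigeonhole principle, there is a set $\cU$ of primes less than $p^{\frac1r}$ with
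\begin{equation}\label{eq:U}
|\cU|\gg p^{\frac3{4r}}/\log p
\end{equation}
such that all the points $un_0/p$, $u\in\cU$, lie in one arc $[\theta,\theta+\frac1{4H}]$. For $u\in\cU$ and $n\in\cP$, the point $un/p-\theta$ then lies in $[0,\frac1{2H}]$ modulo $1$. The Fej\'er kernel
\[
F(y)=\Big(\frac{\sin\pi Hy}{H\sin\pi y}\Big)^2=\frac1H\sum_{|h|<H}\Big(1-\frac{|h|}H\Big)\ue(hy)
\]
is non-negative, and is at least $4/\pi^2$ on that arc. Put $\gamma_h=(1-|h|/H)\ue(-h\theta)$, which does not depend on $u$. Using \eqref{eq:homog}, we obtain
\begin{align}
\sum_{n\in\cP}|f(n)|^4&\ll\frac1{|\cU|}\sum_{u\in\cU}\sum_{n\in\bF_p}F\Big(\frac{un}p-\theta\Big)|f(n)|^4\notag\\
&=\frac{p^{\frac12}}{H|\cU|}\sum_{u\in\cU}\sum_{\mathbf m\in\cM^4}\alpha_{m_1}\alpha_{m_2}\overline{\alpha_{m_3}\alpha_{m_4}}\sum_{|h|<H}\gamma_hC(\mathbf m/u,h).\label{eq:expand}
\end{align}

\smallskip
\emph{The degenerate terms.} By Lemma \ref{lm:individual} and \eqref{eq:paired}, the terms of \eqref{eq:expand} with $h=0$ contribute
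\[
\ll H^{-1}(p+p^{\frac12}M^2)\ll H^{-1}p^{\frac12}M^2,
\]
since $M\geq p^{\frac14}$. Let $X$ be as in Proposition \ref{prop:key}. For each $u$, apply \eqref{eq:SZ} to the polynomial $P(\mathbf m/u)$. Together with Lemma \ref{lm:individual}, this shows that the terms with $h\neq0$ and $\mathbf m/u\notin X$ contribute $O(p^{\frac12}M^{\frac32})$. By \eqref{eq:Theta}, both contributions are $O(p^{\frac12}M^2\varTheta)$.

\smallskip
\emph{The generic terms.} For $\xi\in(\bF_p^\times)^4$ put
\[
\nu(\xi)=\sum_{u\in\cU}|\alpha_{ux_1}\alpha_{ux_2}\alpha_{ux_3}\alpha_{ux_4}|,\qquad
D(\xi)=\sum_{0<|h|<H}\gamma_hC(\xi,h).
\]
Let $l=8r$. By H\"older's inequality, the remaining terms of \eqref{eq:expand} contribute at most
\begin{equation}\label{eq:Holder}
\frac{p^{\frac12}}{H|\cU|}\sum_{\xi\in X(\bF_p)}\nu(\xi)|D(\xi)|\leq\frac{p^{\frac12}}{H|\cU|}\varPi_1^{1-\frac1l}(\varPi_2\varPi_3)^{\frac1{2l}},
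\end{equation}
where
\[
\varPi_1=\sum_\xi\nu(\xi),\qquad\varPi_2=\sum_\xi\nu(\xi)^2,\qquad\varPi_3=\sum_{\xi\in X(\bF_p)}|D(\xi)|^{2l}.
\]
Clearly $\varPi_1=|\cU|\|\bal\|_1^4\leq|\cU|M^2$. Since $\sum_x|\alpha_{ux}\alpha_{u'x}|\leq1$, Lemma \ref{lm:dilate} gives
\[
\varPi_2=\sum_{u,u'\in\cU}\Big(\sum_x|\alpha_{ux}\alpha_{u'x}|\Big)^4\ll|\cU|M^{\frac1r}.
\]
Since $H^l\geq p^2$, Proposition \ref{prop:key} gives $\varPi_3\ll H^{2l}p^2$. Hence \eqref{eq:Holder} is
\[
\ll p^{\frac12}M^2\Big(\frac{p^2M^{\frac1r}}{M^4|\cU|}\Big)^{\frac1{16r}}\ll p^{\frac12}M^2\varTheta\log p,
\]
by \eqref{eq:U} and \eqref{eq:Theta}. This proves Theorem \ref{thm:moment}.\qed

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:main}}
Let $\cP$ be a progression of the stated length containing $\cN$. By H\"older's inequality,
\[
|\cB(\bal,\bbe;K)|\leq\|\bbe\|_2|\cN|^{\frac14}\Big(\sum_{n\in\cP}\Big|\sum_{m\in\cM}\alpha_mK(mn)\Big|^4\Big)^{\frac14}.
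\]
Theorem \ref{thm:main} now follows from Theorem \ref{thm:moment}.

For the corollary take $r=\lceil\frac5{4\varepsilon}\rceil$. Then $3\leq r\leq\frac7{4\varepsilon}$, so that
\[
\frac\varepsilon{120}\leq\frac1{64r},\qquad\frac{\varepsilon^2}{800}\leq\frac1{256r^2}.
\]
Under \eqref{eq:range}, each of the factors $(p^{\frac12}/|\cM|)^{\frac{4r-1}{64r^2}}$ and $(p^{\frac12}/|\cN|)^{\frac14}$ is at most $p^{\frac1{1024r^2}}$. So Theorem \ref{thm:main} improves the trivial bound by the factor $p^{-\frac1{512r^2}}\log p$. It remains to note that $\frac1{512r^2}\geq\frac{\varepsilon^2}{1568}$.\qed

\section{Equidistributions: Proofs of Theorems \ref{thm:Kl} and \ref{thm:ell}}\label{sec:ST}

For $j\geq0$, define the polynomial $U_j$ by $U_j(2\cos\theta)=\sin((j+1)\theta)/\sin\theta$. These polynomials span a dense subspace of the continuous functions on $[-2,2]$, and $\int U_j\,\mathrm d\mu_{\mathrm{ST}}=0$ for $j\geq1$. By Weyl's criterion, it suffices to show that the mean of $U_j$ over each of the two multisets tends to zero, for every fixed $j\geq1$. Replacing $\cM$ by $a\cM$, we may take $a=1$.

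On $\bF_p^\times$, the function $U_j(\kl_2(x,p))$ is $(-1)^j$ times the trace function of the $j$-th symmetric power of the Kloosterman sheaf. This sheaf is admissible, with conductor $O_j(1)$. Corollary \ref{cor:main}, with all coefficients equal to $1$, gives
\[
\frac1{|\cM||\cN|}\sum_{m\in\cM}\sum_{n\in\cN}U_j(\kl_2(mn,p))\ll_{j,\varepsilon}p^{-\frac{\varepsilon^2}{1600}}.
\]
This proves Theorem \ref{thm:Kl}.

For large $p$, the function $U_j(a_p(t)/\sqrt p)$ agrees, away from the zeros of $\varDelta$, with the trace function of an admissible sheaf. Its conductor is bounded in terms of $j$ and the family. At most $|\cN|\deg\varDelta$ pairs $(m,n)$ satisfy $\varDelta(mn)=0$. So the same estimate holds, with a constant depending also on the family. This proves Theorem \ref{thm:ell}.\qed

\end{document}
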